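\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{A free-by-free group without the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Theorem}
\newtheorem*{maincor}{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\H{{\mathcal H}}
\def\re{\operatorname{Re}}

\begin{document}

\maketitle

\begin{abstract}
We show that the fiber of an extension of $F_n$, $n\geq 4$, has
relative property (T) whenever the monodromy has finite index in
$Out(F_n)$. In particular, some semidirect product $F_4\rtimes F_2$
does not have the Haagerup property.
\end{abstract}

\section{Introduction}

One automorphism of a free group can be put in a good position.
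Bestvina and Handel \cite{BH} did this with train track maps, and
Bestvina \cite{Be} later found these maps by minimizing displacement
on Outer space. Hagen and Wise \cite{HW} used train tracks to show that
every hyperbolic group $F_n\rtimes\Z$ acts geometrically on a CAT(0)
cube complex.

How much of this survives when there are two automorphisms? Consider an
extension
$$1\to F_n\to G\to Q\to 1$$
with $Q$ free. A very weak form of cubulation is the {\it Haagerup
property}, which asks for a metrically proper isometric action of $G$
on a Hilbert space. Here is what was known.
\begin{itemize}
\item If $Q=\Z$ then $G$ has the Haagerup property, because the
  property passes to extensions with amenable quotient \cite{CCJJV}.
\item Gautero \cite{Ga} took up the question whether every free-by-free
  group has the Haagerup property, and proved that the Formanek-Procesi
  group does. As far as we know the general question has remained open.
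\item If the fiber is $\Z^n$ instead of $F_n$, the property can fail, as
  it does for $\Z^2\rtimes F_2$ \cite{Bu,Sh}. The proofs use spectral
  measures on the dual of the fiber, so they need it to be abelian.
\end{itemize}

We answer the question in the negative. The failure is as strong as it
could be: the whole fiber may be forced to have a fixed point.

\begin{main}
Let $n\geq 4$ and let $1\to F_n\to G\to Q\to 1$ be an extension such
that the image of the monodromy $Q\to Out(F_n)$ has finite index. Then
the pair $(G,F_n)$ has relative property (T). In particular, $F_n$ fixes
a point whenever $G$ acts isometrically on a Hilbert space.
\end{main}

Nothing is assumed about $Q$ itself, and we may take it to be free.

\begin{maincor}
There are groups without the Haagerup property of each of the following
forms:
\begin{itemize}
\item $F_n\rtimes F_2$, for every $n\geq 4$,
\item $F_n\rtimes F_2$ with injective monodromy $F_2\to Out(F_n)$, for
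  every $n\geq 6$,
\item an amalgam $F_6*_{F_{12}}F_6$.
\end{itemize}
\end{maincor}

The proof uses property (T) for $Aut(F_n)$, due to Kaluba, Nowak and
Ozawa \cite{KNO}, Kaluba, Kielak and Nowak \cite{KKN}, and Nitsche
\cite{Ni}. That theorem cannot be applied to a representation of $G$
directly. When $Q$ is free, $G$ is locally indicable and so has no
nontrivial subgroup with property (T), and the relations of $Aut(F_n)$
need not hold in a representation of $G$. They do hold for the action on
the von Neumann algebra generated by the fiber. We use this action to
find an invariant trace. A trace gives the same value to all primitive
elements in an orbit, and this is enough to produce fixed vectors.

The closest earlier result we know is due to Kropholler, Vidussi and
Walsh \cite{KVW}, who used monodromies onto $Out(F_n)$ to obtain
free-by-free groups that do not virtually algebraically fiber. For an
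abelian fiber, Cornulier and Tessera \cite{CT} and Ioana \cite{Io}
characterized relative property (T) by almost invariant measures on the
dual group. Section \ref{forget} is a noncommutative version of their
idea, with the standard form of a von Neumann algebra playing its usual
role of a substitute for square roots of measures.

\section{Property (T) and von Neumann algebras}

We collect the definitions and the quoted results. All groups are
discrete. For background on property (T) see \cite{BHV}.

Let $\pi$ be a unitary representation of $G$ and $S\subset G$ a finite
set. The {\it displacement} of a unit vector $\xi$ is
$$D_S(\xi)=\max_{s\in S}\|\pi(s)\xi-\xi\|$$

\begin{definition}
A subgroup $N<G$ is {\it rigid} in $G$, or the pair $(G,N)$ has {\it
relative property (T)}, if for every $\delta>0$ there are a finite set
$S\subset G$ and $\epsilon>0$ with the following property. In any
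unitary representation of $G$, every unit vector $\xi$ with
$D_S(\xi)\leq\epsilon$ is within $\delta$ of an $N$-fixed vector. A group
has {\it property (T)} if it is rigid in itself.
\end{definition}

This agrees with the other usual definitions \cite{Jo}. Property (T)
passes to subgroups of finite index.

\begin{thm}[\cite{KNO} for $n=5$, \cite{KKN} for $n\geq 6$, \cite{Ni}
    for $n=4$]\label{T}
The group $Aut(F_n)$ has property (T) for $n\geq 4$.
\end{thm}

The proofs of Theorem \ref{T} are computer assisted. We recall the
standard argument that turns rigidity into a fixed point.

\begin{prop}\label{fixed}
If $N$ is rigid in $G$, then $N$ fixes a point in every isometric action
of $G$ on a Hilbert space. If in addition $N$ is infinite, then $G$ does
not have the Haagerup property.
\end{prop}

\begin{proof}
Let $p$ be a point of the Hilbert space. By Schoenberg's theorem the
function $\varphi_t(g)=\exp(-t\|gp-p\|^2)$ is positive definite for
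$t>0$. So there are a unitary representation $\pi$ and a unit vector
$\xi$ with
$$\|\pi(g)\xi-\xi\|^2=2-2\varphi_t(g)$$
Take $S$ and $\epsilon$ corresponding to $\delta=1/2$. For small $t$ we
have $D_S(\xi)\leq\epsilon$. Then $\|\pi(x)\xi-\xi\|\leq 1$, that is
$\varphi_t(x)\geq 1/2$, for all $x\in N$. Thus the orbit $Np$ is bounded,
and $N$ fixes its circumcenter. If $N$ is infinite, the action is not
proper.
\end{proof}

Now let $M$ be a von Neumann algebra. A state on $M$ is {\it normal} if
it is $\sigma$-weakly continuous. If $M$ acts normally on a Hilbert
space, a unit vector $\xi$ defines the normal state
$\omega_\xi(a)=\langle a\xi,\xi\rangle$, and
\begin{equation}\label{vector}
\|\omega_\xi-\omega_\eta\|\leq 2\|\xi-\eta\|
\end{equation}
The standard form lets us go back from states to vectors in a way that
respects automorphisms.

\begin{thm}[Standard form; \cite{Ha}, {\cite[Chapter IX]{Ta}}]\label{standard}
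For every von Neumann algebra $M$ there are a Hilbert space $L^2(M)$
carrying a faithful normal representation of $M$, a unitary
representation $\alpha\mapsto U_\alpha$ of $Aut(M)$ on $L^2(M)$, and a
unit vector $\omega^{1/2}\in L^2(M)$ for every normal state $\omega$, such
that
\begin{itemize}
\item $\omega(a)=\langle a\,\omega^{1/2},\omega^{1/2}\rangle$ for $a\in M$,
\item $U_\alpha aU_\alpha^*=\alpha(a)$ and
  $U_\alpha\omega^{1/2}=(\omega\circ\alpha^{-1})^{1/2}$,
\item $\|\omega_1^{1/2}-\omega_2^{1/2}\|^2\leq\|\omega_1-\omega_2\|$.
\end{itemize}
\end{thm}

A {\it trace} is a state $\tau$ with $\tau(ab)=\tau(ba)$ for all
$a,b\in M$. It need not be faithful. For projections $p,q\in M$ we denote
by $p\wedge q$ the projection to the intersection of their ranges, and
by $p\vee q$ the projection to the closed span. Both belong to $M$.

\begin{prop}\label{meet}
If $\tau$ is a trace and $p_1,\cdots,p_r\in M$ are projections, then
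$$1-\tau(p_1\wedge\cdots\wedge p_r)\leq\sum_{i=1}^r(1-\tau(p_i))$$
\end{prop}

\begin{proof}
Kaplansky's formula \cite[Chapter V]{Ta} says that $p\vee q-p=v^*v$ and
$q-p\wedge q=vv^*$ for some $v\in M$. Applying $\tau$ gives
$$\tau(p\wedge q)=\tau(p)+\tau(q)-\tau(p\vee q)\geq\tau(p)+\tau(q)-1$$
This is the case $r=2$, and the general case follows by induction.
\end{proof}

For general states the inequality is false. Two distinct lines in the
plane meet only in $0$, although a unit vector can be close to both. This
is why we will need a trace.

\section{Rigid normal subgroups}\label{rigid}

Throughout this section $N$ is a normal subgroup of a group $G$, and
$$E<Aut(N)$$
is the group of automorphisms induced by conjugation in $G$. It contains
the inner automorphisms of $N$. Given a unitary representation $\pi$ of
$G$ on $\H$, let $M$ be the von Neumann algebra generated by $\pi(N)$.
Let $P\in M$ be the projection to the space of $N$-fixed vectors. The
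distance from a unit vector $\xi$ to this space is
$(1-\omega_\xi(P))^{1/2}$, so our goal is to estimate $\omega_\xi(P)$ from
below.

\subsection{Forgetting the kernel}\label{forget}

Since $N$ is normal, every $g\in G$ defines an automorphism
$$\alpha_g(a)=\pi(g)\,a\,\pi(g)^*$$
of $M$. If $g$ centralizes $N$ then $\pi(g)$ commutes with $\pi(N)$, and
hence with $M$. So $\alpha_g$ depends only on the image $\Phi$ of $g$ in
$E$, and we write it as $\alpha_\Phi$. It satisfies
$$\alpha_\Phi(\pi(x))=\pi(\Phi(x))\qquad\mbox{for }x\in N$$
By Theorem \ref{standard} we obtain a unitary representation
$\Phi\mapsto U_\Phi=U_{\alpha_\Phi}$ of $E$ on $L^2(M)$, even though $E$
does not act on $\H$.

\begin{prop}\label{transfer}
Let $\xi\in\H$ be a unit vector and let $\omega$ be the state
$\omega_\xi$ on $M$. If $g\in G$ induces $\Phi\in E$, then
$$\|U_\Phi\,\omega^{1/2}-\omega^{1/2}\|^2\leq 2\,\|\pi(g)\xi-\xi\|$$
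\end{prop}

\begin{proof}
For $a\in M$ we have
$\omega(\alpha_g^{-1}(a))=\langle a\pi(g)\xi,\pi(g)\xi\rangle$, so
$\omega\circ\alpha_\Phi^{-1}=\omega_{\pi(g)\xi}$. By Theorem
\ref{standard} the left side is at most
$\|\omega_{\pi(g)\xi}-\omega_\xi\|$. Now apply (\ref{vector}).
\end{proof}

\begin{remark}
Suppose $G=N\rtimes Q$ and let $\overline Q$ be the image of $Q$ in
$Aut(N)$. The formula $(x,\Phi)\mapsto\pi(x)U_\Phi$ defines a
representation of $N\rtimes\overline Q$ on $L^2(M)$. An element $x\in N$
moves $\omega^{1/2}$ exactly as far as it moves $\xi$, and the two vectors
are equally far from the $N$-fixed vectors, because these quantities
depend only on $\omega$. With Proposition \ref{transfer} this shows that
$N$ is rigid in $N\rtimes Q$ if it is rigid in $N\rtimes\overline Q$. The
converse is clear. For abelian $N$ see \cite{CT}.
\end{remark}

\subsection{An invariant trace}

\begin{prop}\label{trace}
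Suppose $E$ has property (T) and let $0<\theta<1$. There are a finite set
$S\subset G$ and $\epsilon>0$ such that for every $\pi$ and every unit
vector $\xi$ with $D_S(\xi)\leq\epsilon$ there is a normal trace $\tau$
on $M$ with
\begin{itemize}
\item $\tau\circ\alpha_\Phi=\tau$ for all $\Phi\in E$, and
\item $\|\tau-\omega_\xi\|\leq\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a finite set $K\subset E$ and $\kappa>0$ so that, in any unitary
representation of $E$, a unit vector with $D_K\leq\kappa$ is within
$\theta/4$ of a fixed vector. Let $S\subset G$ be a finite set that maps
onto $K$, and let $\epsilon=\kappa^2/2$.

Suppose $D_S(\xi)\leq\epsilon$ and put $\omega=\omega_\xi$. By Proposition
\ref{transfer} we have $D_K(\omega^{1/2})\leq\kappa$ in $L^2(M)$. So
$\omega^{1/2}$ is within $\theta/4$ of an $E$-fixed vector. After
normalizing it we get an $E$-fixed unit vector $\eta$ with
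$\|\eta-\omega^{1/2}\|\leq\theta/2$. Let $\tau=\omega_\eta$. Then
$\|\tau-\omega\|\leq\theta$ by (\ref{vector}), and
$$\tau(\alpha_\Phi(a))=\langle aU_\Phi^*\eta,U_\Phi^*\eta\rangle=\tau(a)$$
for all $\Phi\in E$ and $a\in M$.

It remains to see that $\tau$ is a trace. Let $u=\pi(x)$ with $x\in N$.
Conjugation by $u$ is one of the automorphisms $\alpha_\Phi$, so
$$\tau(ua)=\tau(u(au)u^*)=\tau(au)$$
for all $a\in M$. The linear span of $\pi(N)$ is $\sigma$-weakly dense in
$M$ and $\tau$ is normal. Therefore $\tau(ba)=\tau(ab)$ for all
$a,b\in M$.
\end{proof}

\subsection{Fixed vectors}

Once we have a trace, it suffices to control the generators of $N$ one
at a time.

\begin{prop}\label{cyclic}
Suppose $x_1,\cdots,x_r$ generate $N$. If $\tau$ is a normal trace on $M$
and
$$\re\tau(\pi(x_i^k))\geq 1-\sigma$$
for all $i$ and all $k\geq 1$, then $\tau(P)\geq 1-r\sigma$.
\end{prop}

\begin{proof}
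Let $p_i$ be the projection to the space of vectors fixed by $\pi(x_i)$.
By the mean ergodic theorem the averages
$$\frac 1m\sum_{k=1}^m\pi(x_i^k)$$
converge strongly to $p_i$. They have norm at most 1, so they also
converge $\sigma$-weakly. Thus $p_i\in M$ and $\tau(p_i)\geq 1-\sigma$.
Since $P=p_1\wedge\cdots\wedge p_r$, the statement follows from
Proposition \ref{meet}.
\end{proof}

We can now state the general criterion. For $Y\subset N$ write
$EY=\{\Phi(y)\mid\Phi\in E,\ y\in Y\}$.

\begin{thm}\label{criterion}
Suppose that
\begin{itemize}
\item $E$ has property (T), and
\item there are generators $x_1,\cdots,x_r$ of $N$ and a finite set
  $Y\subset N$ such that every positive power of every $x_i$ is a
  product of two elements of $EY$.
\end{itemize}
Then $N$ is rigid in $G$.
\end{thm}

\begin{proof}
Given $\delta>0$, choose $0<\theta<1$ with $(8r+1)\theta\leq\delta^2$.
Take $S$ and $\epsilon$ from Proposition \ref{trace}. We may enlarge $S$
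so that it contains $Y$, and decrease $\epsilon$ so that
$\epsilon^2\leq 2\theta$. Let $\xi$ be a unit vector with
$D_S(\xi)\leq\epsilon$, and let $\tau$ be the trace provided by the
proposition.

For $x\in N$ define
$$|x|=\big(2-2\re\tau(\pi(x))\big)^{1/2}=\|\pi(x)\tau^{1/2}-\tau^{1/2}\|$$
The second expression shows that $|xx'|\leq|x|+|x'|$. The first shows
that $|\Phi(x)|=|x|$ for all $\Phi\in E$.

If $y\in Y$ then
$$\re\omega_\xi(\pi(y))=1-\tfrac 12\|\pi(y)\xi-\xi\|^2\geq 1-\theta$$
Hence $\re\tau(\pi(y))\geq 1-2\theta$, that is $|y|\leq 2\sqrt\theta$. By
invariance the same bound holds on all of $EY$. The second assumption
now gives $|x_i^k|\leq 4\sqrt\theta$, or equivalently
$$\re\tau(\pi(x_i^k))\geq 1-8\theta$$
for all $i$ and $k\geq 1$. By Proposition \ref{cyclic} we have
$\tau(P)\geq 1-8r\theta$. Therefore
$$\|\xi-P\xi\|^2=1-\omega_\xi(P)\leq 8r\theta+\theta\leq\delta^2$$
and $P\xi$ is the required $N$-fixed vector.
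\end{proof}

\section{Free-by-free groups}

We now specialize to $N=F_n$. Recall that an element of $F_n$ is {\it
primitive} if it belongs to a basis.

\begin{main}
If $n\geq 4$ and the monodromy of $1\to F_n\to G\to Q\to 1$ has image of
finite index in $Out(F_n)$, then $F_n$ is rigid in $G$.
\end{main}

\begin{proof}
The group $E$ is the preimage in $Aut(F_n)$ of the image of the
monodromy. It has finite index, so it has property (T) by Theorem
\ref{T}. Since $Aut(F_n)$ acts transitively on primitive elements, they
fall into finitely many $E$-orbits. Let $Y$ contain one element from
each. If $x_1,\cdots,x_n$ is a basis and $j\neq i$, then
$$x_i^k=x_j^{-1}\cdot(x_jx_i^k)$$
and both factors are primitive. So Theorem \ref{criterion} applies.
\end{proof}

The statement about fixed points follows from Proposition \ref{fixed}.
It also follows that $F_n$ has bounded orbits whenever $G$ acts on a
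CAT(0) cube complex, of finite or infinite dimension. Indeed, the
combinatorial distance between vertices is the square of the distance in
a Hilbert space on which $G$ acts isometrically \cite{NR}.

For an explicit example, let $F_4=\langle x_1,x_2,x_3,x_4\rangle$ and
let the generators $t_1,\cdots,t_4$ of another free group act by
Nielsen's generators of $Aut(F_4)$:
$$t_1:x_1\leftrightarrow x_2,\qquad t_2:x_i\mapsto x_{i+1},\qquad
t_3:x_1\mapsto x_1^{-1},\qquad t_4:x_1\mapsto x_1x_2$$
Here indices are taken mod 4, and basis elements that are not mentioned
are fixed. The semidirect product has 8 generators and 16 relations. It
is the fundamental group of a finite aspherical 2-complex, and it does
not have the Haagerup property.

\begin{cor}
There are groups without the Haagerup property of the form $F_n\rtimes
F_2$ for every $n\geq 4$, of the form $F_n\rtimes F_2$ with injective
monodromy for every $n\geq 6$, and of the form $F_6*_{F_{12}}F_6$.
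\end{cor}

\begin{proof}
By a theorem of B.~H.~Neumann \cite{Ne}, for $n\geq 4$ the group
$Aut(F_n)$ is generated by two elements $\Phi_1,\Phi_2$. In the
corresponding semidirect product
$$G_n=\langle F_n,t_1,t_2\mid t_jxt_j^{-1}=\Phi_j(x)\mbox{ for }x\in F_n,\
j=1,2\rangle$$
the fiber is rigid. This gives the first family. As the Haagerup property
passes to subgroups, it suffices to find groups of the other two forms
that contain $G_4$.

For $n\geq 6$ write $F_n=A*B$ with $A$ of rank 4. Let $F_2$ act on $A$ as
in $G_4$. Since $B$ has rank at least 2 we can embed $F_2$ in $B$, and we
let it act on $B$ by conjugation. The resulting group $F_n\rtimes F_2$
contains $A\rtimes F_2=G_4$. Suppose $q\in F_2$ acts on $F_n$ as
conjugation by some $g\in F_n$. Then $g$ normalizes both $A$ and $B$, so
$g\in A\cap B=1$. Thus $q$ acts trivially on $B$, and $q=1$ because $B$
has trivial center. So the monodromy is injective.

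Finally, embed $F_{12}=F_4*F_4*F_4$ in $F_4*\langle u_1,u_2\rangle$ by
using the maps
$$x\mapsto x,\qquad x\mapsto u_1xu_1^{-1},\qquad x\mapsto u_2xu_2^{-1}$$
on the three factors, and in $F_4*\langle v_1,v_2\rangle$ by using
$$x\mapsto x,\qquad x\mapsto v_1\Phi_1(x)v_1^{-1},\qquad
x\mapsto v_2\Phi_2(x)v_2^{-1}$$
Both homomorphisms are injective by the normal form in a free product.
The amalgam is
$$\langle F_4,u_1,u_2,v_1,v_2\mid u_jxu_j^{-1}=v_j\Phi_j(x)v_j^{-1}\rangle$$
Substituting $t_j=v_j^{-1}u_j$ identifies it with
$G_4*\langle v_1,v_2\rangle$.
\end{proof}

\begin{remark}
If $Q$ has property (T) then so does the group $G$ in the theorem, since
it has a rigid normal subgroup with a quotient that has property (T). An
example is $F_n\rtimes Aut(F_n)$ for $n\geq 4$. This group has index 2 in
the stabilizer in $Out(F_{n+1})$ of the conjugacy class of the free
factor $F_n$.
\end{remark}

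Rigidity of the fiber cannot occur without displacement on Outer space.
As in \cite{Be}, the displacement of $\Phi\in Out(F_n)$ at a marked metric
graph $\Gamma$ is the logarithm of the least Lipschitz constant of a map
$\Gamma\to\Gamma$ representing $\Phi$. Its infimum over Outer space is 0
for each of the four Nielsen generators above, but not for all of their
products.

\begin{prop}
Let $1\to F_n\to G\to Q\to 1$ be an extension with $n\geq 2$. Suppose that
the infimum of the displacement is 0 for every element in the image of
the monodromy. Then no nontrivial subgroup of $F_n$ is rigid in $G$.
\end{prop}

\begin{proof}
An $L$-Lipschitz map $\Gamma\to\Gamma$ has norm at most $L$ on
$H_1(\Gamma;\R)$, where the norm of a cycle is its total length. So the
eigenvalues of every element of $G$ on $H_1(F_n;\R)$ have modulus at most
1. Let $G_0<G$ be the finite index subgroup that acts trivially on
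$H_1(F_n;\Z/3)$. An element of $G_0$ acts on $H_1(F_n;\Z)$ by a matrix
$I+3B$, where $B$ is integral and has all eigenvalues of modulus at most
$2/3$. Such a matrix $B$ is nilpotent. By Kolchin's theorem $G_0$ acts on
$H_1(F_n;\Z)$ by unipotent upper triangular matrices in a suitable
basis.

Let $\gamma_1=F_n,\gamma_2,\cdots$ be the lower central series. Each
$\gamma_i/\gamma_{i+1}$ is an equivariant quotient of a tensor power of
$H_1(F_n;\Z)$. So $F_n/\gamma_{c+1}$ has a finite series of
$G_0$-invariant normal subgroups such that $G_0$ acts trivially on the
successive quotients. By Kaloujnine's theorem the image $G_c$ of $G_0$ in
$Aut(F_n/\gamma_{c+1})$ is nilpotent.

Given $1\neq x\in F_n$, choose $c$ with $x\notin\gamma_c$. The quotient of
$F_n/\gamma_{c+1}$ by its center is the torsion-free group
$F_n/\gamma_c$, so $x$ has infinite order in $G_c$. Countable amenable
groups have the Haagerup property \cite{CCJJV}. Therefore $G_0$ acts
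isometrically on a Hilbert space so that $x$ has unbounded orbits, and
the same is true for the induced action of $G$. By Proposition
\ref{fixed} no subgroup containing $x$ is rigid.
\end{proof}

\begin{remark}
Let $N$ be the fundamental group of a closed orientable surface of genus
at least 2, with standard generators $a_i,b_i$. The element $b_ia_i^k$ is
the image of $b_i$ under a power of a Dehn twist, and similarly for
$a_ib_i^k$ and $a_i$. So the second assumption of Theorem \ref{criterion}
holds whenever $E$ has finite index in $Aut(N)$. Thus property (T) for
the mapping class group of the surface with one marked point would give a
surface-by-free group without the Haagerup property.
\end{remark}

Two cases are not reached by this argument. It says nothing for $n=2,3$,
where $Aut(F_n)$ does not have property (T). It also produces no
hyperbolic groups: $G_n$ contains the direct product of $F_n$ and the
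kernel of $F_2\to Aut(F_n)$. We do not know whether the theorem of Hagen
and Wise extends to all hyperbolic free-by-free groups, or even whether
all such groups have the Haagerup property.

\end{document}
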